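\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\def\Z{{\mathbb Z}}\def\Q{{\mathbb Q}}\def\R{{\mathbb R}}\def\C{{\mathbb C}}
\def\A{{\mathbb A}}\def\V{{\mathbb V}}\def\E{{\mathbb E}}\def\HH{{\mathbb H}}
\def\Sp{\operatorname{Sp}}\def\SO{\operatorname{SO}}\def\SL{\operatorname{SL}}
\def\U{\operatorname{U}}\def\Sym{\operatorname{Sym}}\def\vol{\operatorname{vol}}
\def\e{{\mathfrak e}}\def\p{{\mathfrak p}}\def\K{{\mathcal K}}
\def\<{\langle}\def\>{\rangle}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}
\begin{document}
\title[Saito--Kurokawa lifts]{The Hodge structure and the motive of a Saito--Kurokawa lift}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

\noindent
In \cite{CFS} Cynk, Freitag and Salvati Manni study a Siegel threefold with a rigid Calabi--Yau model. From its equations they obtain a correspondence with the self fibre product of an elliptic modular surface, and so they identify its third cohomology with that of a newform of weight 4. The holomorphic three-form is a Saito--Kurokawa lift, cf.\ \cite{vGN}. For Galois representations the phenomenon is general: every such lift of a newform $f$ puts the representation of $f$ into the cohomology of a Siegel threefold \cite{We}. The Tate conjecture therefore predicts a correspondence with a Kuga--Sato variety in every level and weight. Such correspondences have been found only in a few small levels, where equations are available.

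Our aim is to treat all levels and all cohomological weights. We prove that \emph{the Saito--Kurokawa lifting is always induced by a Hodge class}. We also prove that \emph{it is induced by a motivated cycle}, in the sense of Andr\'e, whenever the central $L$-value of $f$ is not zero. Such a cycle is absolutely Hodge and Galois invariant, and it is algebraic if the Lefschetz standard conjecture holds. We do not construct algebraic cycles unconditionally. When the central value vanishes, we do not prove that the Hodge class is Galois invariant.\smallskip

The closest earlier results concern other liftings. Ichino and Prasanna \cite{IP} realized the Jacquet--Langlands correspondence by Hodge classes, restricted from a larger Shimura variety. For the Yoshida lift of two cusp forms, Lemma \cite{Le} and Sweeting \cite{Sw} realized the constituent of smaller weight, by algebraic cycles in the generic case and by Hodge classes otherwise. Sweeting points out that her construction does not appear to reach the other constituent, which is the one that carries the holomorphic forms. The classes considered here are of that second kind.\medskip

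We use two independent methods. The first is transcendental. We compute the periods of a lift over Bianchi manifolds and then apply the Riemann relations. The use of half integral weight for period relations goes back to Oda \cite{Od1}, \cite{Od2} and Shimura \cite{Sh}. In level one, the resulting formula for the norm of a lift is that of Kohnen and Skoruppa \cite{KS}.

The second is geometric. The Siegel threefold and the Kuga--Sato threefold are both divisors in a Hermitian modular fourfold, one in the interior and one at the boundary. We connect them by a holomorphic three-form on the fourfold. This is a cohomological counterpart of the pole of Furusawa's integral \cite{Fu}.

\section{Modular varieties}

\noindent
Let $f$ be a newform of weight $2k-2$, $k\ge3$, with trivial character. Let $E\subset\R$ be its field of coefficients, which is totally real. The letter $\sigma$ runs over the embeddings of $E$. We denote by $M(f)$ the motive of $f$ \cite{So}. It has rank two over $E$ and lies in the cohomology of a Kuga--Sato variety.

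Let $\mathcal A_2[N]$, $N\ge3$, be the moduli space over $\Q$ of principally polarized abelian surfaces with full level $N$ structure. Put $a=k-3$. Let $\V$ be the local system of highest weight $(a,a)$ in the $2a$-th tensor power of the first cohomology of the universal surface. We write $H_!$ for the image of cohomology with compact support, and
$$H(f)\subset H^3_!(\mathcal A_2[N],\V)\otimes E$$
for the eigenspace of the Hecke operators outside $N$ which belongs to the spinor $L$-function $\zeta(s-k+1)\zeta(s-k+2)L(f,s)$.

By a motive we mean a Nori motive over $\Q$. These form a rigid abelian tensor category, which contains the groups $H^i$ and $H^i_c$ of all varieties. Pullbacks, cup products, Poincar\'e duality and the usual long exact sequences are morphisms in it. Its pure objects form Andr\'e's category, in which the morphisms are the motivated correspondences; see \cite{An}, \cite{Ar}, \cite[Ch.~9, 10]{HM}. In particular $H(f)$ is a pure motive.

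We recall what we need about the lifting.
\begin{itemize}
\item[(A)] The group $H^3_!$ is the cuspidal cohomology. The representations $\Pi$ of $\operatorname{PGSp}_4(\A)$ which contribute to $H(f)$ have multiplicity one, are holomorphic of weight $k$, and are theta lifts of cusp forms of weight $k-1/2$ with the eigenvalues of $f$. Each $\Pi$ contributes copies of a rank two motive $M(\Pi)$, whose Galois representation is that of $f$. See \cite{PS}, \cite{Sc}, \cite{We}.
\item[(B)] If $L(f,k-1)\ne0$, then each such $\Pi$ is a theta lift from the orthogonal similitude group of a definite quaternion algebra $B$. Indeed, by \cite{Sc} its local components are those of the lift of $f^B\boxtimes 1$ for a suitable $B$. This lift is non-zero exactly when $L(f,k-1)\neq0$, cf.\ \cite[\S3.2]{Ok}.
\end{itemize}
With these notations our results are the following.

\begin{thm}\label{hodge}
As a Hodge structure with coefficients in $E$, the space $H(f)$ is isomorphic to a sum of copies of $M(f)$.
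\end{thm}

\begin{thm}\label{motive}
If $L(f,k-1)\ne0$, then $H(f)$ is isomorphic to a sum of copies of $M(f)$ in Andr\'e's category of motives over $\Q$.
\end{thm}

\noindent
For the first theorem we use the orthogonal model. Let $V=\Q^5$ with
$$Q(x)=(x,x)=x_1x_2+x_3x_4-x_5^2 ,$$
so that $\SO(V)\cong\operatorname{PGSp}_4$. Let $\mathcal D$ be the space of oriented positive planes in $V_\R$. We represent its points by vectors $Z\in V_\C$ with $(Z,Z)=0$ and $(Z,\bar Z)=2$. Let $\K$ be the image of the principal congruence subgroup of level $N$. Then $H(f)$ is also the corresponding eigenspace in the cohomology of
$$X=\SO(V)(\Q)\backslash\mathcal D\times\SO(V)(\A_f)/\K .$$
Up to a Tate twist, $\V$ is the trace free part of $\Sym^aV$.

The tangent space of $\mathcal D$ at a plane $z$ is $\operatorname{Hom}(z,z^\perp)$, and we give it the standard Euclidean metric. For $x\in V$ with $Q(x)=m>0$ put
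$$\mathcal D_x=\{x/\sqrt m+iy;\quad y\in x^\perp_\R,\ Q(y)=1\}.$$
This totally real submanifold consists of two copies of hyperbolic three-space of curvature $-1$. We normalize the invariant holomorphic three-form $dZ$, homogeneous of degree 3, so that it restricts to the volume form on $\mathcal D_x$. A cusp form $F$ of weight $k$ gives the $\V$-valued form $\omega_F=F(Z)\,Z^a\,dZ$, and
\begin{equation}\label{cup}
\int_X\omega_F\wedge\bar\omega_G=\pm 2^ki\,(F,G),\qquad (F,G)=\int_XF\bar G\,d\!\vol .
\end{equation}

Let $\chi$ be the trivial character for even $k$ and the odd character modulo 4 for odd $k$. We set
$$\Omega_\sigma=\pi^{-k}L(f^\sigma,k),\qquad
\Omega'_\sigma=\pi^{3-2k}L(f^\sigma\otimes\chi,2k-3).$$
These numbers are real. They are non-zero, since the Euler products converge for $s>k-1/2$. We write $x_\sigma\sim y_\sigma$ if $x_\sigma=\sigma(\alpha)y_\sigma$ for all $\sigma$, with one $\alpha\in E$, possibly zero.

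\section{Forms of half integral weight}

\noindent
Put $\kappa=k-1/2$ and $\tau=u+iv$. Let $\Lambda=n\Z^5\subset V$, and let $\Lambda'$ be its dual with respect to $2(x,y)$. We denote by $S_\kappa\subset M_\kappa$ the spaces of cusp forms and of modular forms of weight $\kappa$ for the Weil representation on $\C[\Lambda'/\Lambda]$. Their elements have expansions
$$h=\sum_{\mu}\sum_{m\equiv Q(\mu)}c(m,\mu)q^m\e_\mu,\qquad c(m,-\mu)=(-1)^kc(m,\mu).$$
For $p\nmid 2n$ there is a self-adjoint Hecke operator \cite{BS}, which replaces $c(m,\mu)$ by
$$c(p^2m,p\mu)+\Bigl(\frac{-m}p\Bigr)p^{k-2}c(m,\mu)+p^{2k-3}c(m/p^2,\mu/p).$$
Let $S(f)\subset S_\kappa$ be the eigenspace with the eigenvalues $a_p(f)$.

Take $n'$ divisible by 24 and by the level of $\Lambda$. Let $\mathcal W$ be the space of $\C[\Lambda'/\Lambda]$-valued functions whose components are modular forms of weight $\kappa$ for $\Gamma(n')$, with the multiplier of $\eta$. The metaplectic group over $\Z$ acts on $\mathcal W$ through a finite quotient, and the space of invariants is $M_\kappa$. The next lemma is essentially due to McGraw \cite{McG}.

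\begin{lm}\label{average}
The averaging map $\mathcal W\to M_\kappa$ commutes with the action of $\operatorname{Aut}(\C)$ on Fourier coefficients.
\end{lm}
\begin{proof}
Let $S,T$ be the usual generators. The group is also generated by $T$ and $T'=ST^{-1}S^{-1}$. Suppose that an automorphism raises the $n'$-th roots of unity to the power $t$, and let $tt'\equiv1$ mod $n'$. It is enough to see that it conjugates $T$ into $T^t$ and $T'$ into $T'^{\,t'}$. For $T$ this is clear.

In the Weil representation the entries of $T'$ are
$$|\Lambda'/\Lambda|^{-1}\sum_\nu e^{2\pi i(-Q(\nu)+2(\nu,\mu-\mu'))},$$
and one substitutes $t'\nu$ for $\nu$. For scalar forms of integral weight the assertion is Shimura's reciprocity law. Half integral weight is reduced to this case by multiplication with $\eta$, because $t\equiv t'$ mod 24.
\end{proof}

\noindent
In particular $M_\kappa$ has a basis with rational coefficients, $S(f)$ has a basis with coefficients in $E$, and $S(f)^\sigma=S(f^\sigma)$. \emph{From now on $h\in S(f)$ has coefficients in $E$.} For $\psi\in\{1,\chi\}$ and $m>0$ we consider
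$$D_\psi(h,m,\mu;s)=\sum_{r\ge1}\psi(r)\,c(r^2m,r\mu)\,r^{-s}.$$
Let $\chi_{-m}$ be the character of $\Q(\sqrt{-m})$.

\begin{lm}\label{dirichlet}
The series converges absolutely for $s>\kappa$. For integers $s>\kappa$ we have
$$D_\psi(h^\sigma,m,\mu;s)\sim\frac{L(f^\sigma\otimes\psi,s)}{L(s-k+2,\psi\chi_{-m})}.$$
\end{lm}
\begin{proof}
Let $\Sigma$ be the set of primes which divide $2n$ or at which $m$ is not a unit. By the Hecke relations the series is the product of
$$\prod_{p\notin\Sigma}\frac{1-\psi\chi_{-m}(p)p^{k-2-s}}{1-\psi(p)a_p(f)p^{-s}+p^{2k-3-2s}}$$
and of the partial sum over those $r$ which are composed of primes in $\Sigma$.

After rescaling $\tau$, the components of $h$ lie in a space of cusp forms for some $\Gamma_1(n'')$, where $n''$ is divisible by all $p\in\Sigma$. On tuples of such forms the substitutions $c(m,\mu)\mapsto c(p^2m,p\mu)$ define commuting operators $U_p$, which preserve rationality. By Hecke's bound their eigenvalues have absolute value at most $p^\kappa$. So the partial sum converges absolutely for $s>\kappa$, and it is a Fourier coefficient of $\prod_{p\in\Sigma}(1-\psi(p)p^{-s}U_p)^{-1}h$. For integral $s$ this operator is rational. The missing Euler factors are conjugates of a non-zero element of $E$.
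\end{proof}

\noindent
We deduce a vector valued version of a theorem of Shimura \cite{Sh}. The forms used in the proof are variants of the Poincar\'e square series of \cite{Wi}.

\begin{prop}\label{petersson}
If $h'\in S_\kappa$ has coefficients in $E$, then the Petersson products satisfy $(h^\sigma,h'^\sigma)\sim\Omega'_\sigma$.
\end{prop}
\begin{proof}
The components of $\vartheta=\sum_{r\in\Z}\chi(r)q^{r^2m}\e_{r\mu}$ are modular forms of weight $1/2$ and of some level $n'$. Let $\mathcal E$ be the Eisenstein series of weight $k-1$ for $\Gamma(n')$ attached to the cusp $\infty$. It has rational coefficients. Let $P_{m,\mu}\in M_\kappa$ be the average of $\vartheta\mathcal E$.

For $k=3$ the series $\mathcal E$ is defined by Hecke summation and contains a rational multiple of $1/\pi v$. In this case we first make $\vartheta\mathcal E$ holomorphic by subtracting a rational multiple of $\bigl(q\frac d{dq}-\frac1{8\pi v}\bigr)\vartheta$, which is orthogonal to all cusp forms.

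By Lemma~\ref{average} the form $P_{m,\mu}$ has rational coefficients. Unfolding $\mathcal E$ shows that $(h^\sigma,P_{m,\mu})$ is a fixed non-zero rational multiple of
$$\int_0^\infty\!\!\int_0^1\<h^\sigma,\vartheta\>v^{\kappa-2}du\,dv
=\frac{2\,\Gamma(k-\frac32)}{(4\pi m)^{k-3/2}}\,D_\chi(h^\sigma,m,\mu;2k-3).$$
The first factor lies in $\pi^{2-k}\sqrt m\,\Q$. The character $\chi\chi_{-m}$ has the parity of $k-1$, so $L(k-1,\chi\chi_{-m})\in\pi^{k-1}\sqrt m\,\Q^\times$. Now Lemma~\ref{dirichlet} gives $(h^\sigma,P_{m,\mu})\sim\Omega'_\sigma$.

The orthogonal projection $M_\kappa\to S(f)$ is a polynomial over $E$ in the Hecke operators, and its conjugates are the projections onto the spaces $S(f^\sigma)$. It remains to see that the projections of the $P_{m,\mu}$ span $S(f)$. If a form in $S(f)$ is orthogonal to all of them, then all its values $D_\chi(\cdot,m,\mu;2k-3)$ vanish. By M\"obius inversion all its coefficients vanish.
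\end{proof}

\section{Periods over Bianchi manifolds}

\noindent
For $x\in V$ let $x^-$ be the component orthogonal to the plane of $Z$. The theta kernel
$$\Theta(\tau,Z,g)=v^{3/2}\sum_{x\in g\Lambda'}(x,Z)^k\,q^{Q(x)}e^{4\pi vQ(x^-)}\,\e_{g^{-1}x},\qquad g\in\SO(V)(\A_f),$$
has weight $\kappa$ in $\tau$. The Petersson product $F_h=(h,\Theta)$ is a holomorphic cusp form of weight $k$, see \cite{Od1}, \cite[Thm.~14.3]{Bo}. By (A) we can choose $n$ so that every holomorphic form which contributes to $H(f)$ is the lift of a $\K$-invariant element of $S(f)\otimes\C$. In the integrals below we may pass to a subgroup of $\K$ which acts trivially on $\Lambda'/\Lambda$; this only introduces rational factors.

Let $Q(x)=m>0$, put $H_x=\SO(x^\perp)$, and let $g\in\SO(V)(\A_f)$. The oriented manifold
$$C=H_x(\Q)\backslash\mathcal D_x\times H_x(\A_f)/(H_x(\A_f)\cap g\K g^{-1})$$
maps properly to $X$, and it carries the flat rational section $x^a$. We put
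$$p_C(F)=\int_C(\omega_F,x^a)=m^{a/2}\int_CF\,d\!\vol .$$
The space $x^\perp$ is isotropic and has discriminant $-m$. So the components of $C$ are commensurable with the Bianchi orbifold of $\Q(\sqrt{-m})$, and Humbert's formula gives
\begin{equation}\label{humbert}
\vol(C)\in\sqrt m\,L(2,\chi_{-m})\,\Q .
\end{equation}
The following lemma is due to Oda \cite{Od1}. We give the proof because we need the constant.

\begin{lm}\label{oda}
For a cusp form $F$ of weight $k$, the function $F^\sharp=\int_XF\Theta\,d\!\vol$ belongs to $S_\kappa$. Each of its coefficients is a finite sum of numbers $p_C(F)/8$, over a set of cycles which does not depend on $F$.
\end{lm}
\begin{proof}
We unfold the sum over $x$. The vector $0$ contributes nothing. Neither do the other isotropic vectors, since their stabilizers contain a unipotent radical.

Let $Q(x)\ne0$. The integral of $F(Z)(x,Z)^k$ over $H_x(\Q)\backslash H_x(\A)$ is a holomorphic function on $\mathcal D$, invariant under $H_x(\R)$. The general orbit is a real hypersurface, so the function is locally constant. If $Q(x)<0$ it is zero, because it vanishes where $(x,Z)=0$.

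If $Q(x)=m>0$, we evaluate it on $\mathcal D_x$ and get $m^{k/2}\int_CF\,d\!\vol$. The remaining integral is over $H_x(\R)\backslash\SO(V_\R)$, which is the quadric $Q=m$. Its invariant measure is the product of the angular measure in the positive plane and the Lebesgue measure in $w=x^-/\sqrt m\in\R^3$. Near $\mathcal D_x$ the distance from $\mathcal D_x$ is $|w|$ to first order, and this fixes the normalization. The contribution is therefore
$$q^m\,m^{k/2}\int_CF\,d\!\vol\cdot v^{3/2}\int_{\R^3}e^{-4\pi vm|w|^2}dw=\tfrac18\,p_C(F)\,q^m.\qedhere$$
\end{proof}

\begin{lm}\label{period}
We have $p_C(F_{h^\sigma})\sim\Omega_\sigma$.
\end{lm}
\begin{proof}
We may assume that $x$ is primitive in $g\Lambda'$. Let $\mu$ be the class of $g^{-1}x$. On $\mathcal D_x$ the terms of $\Theta$ which belong to the line $\Q x$ add up to
$$\Theta_x=v^{3/2}\sum_{r\in\Z}(r\sqrt m)^kq^{r^2m}\e_{r\mu}.$$
The space $x^\perp$ has dimension 4 and Witt index 1. Hence its theta integral converges, and by the Siegel--Weil formula \cite{KR} it equals the analytically continued Eisenstein series. We apply this to the second summand of $V=\Q x\oplus x^\perp$. It shows that the mean value of $\Theta$ over $C$ is the value at $s=0$ of
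$$\sum_{\gamma\in\Gamma_\infty\backslash\SL(2,\Z)}(v^s\Theta_x)|_\kappa\gamma .$$
We pair this with $h^\sigma$, unfold for large $s$, and continue to $s=0$ by Lemma~\ref{dirichlet}. The mean value of $F_{h^\sigma}$ over $C$ comes out as
$$\sum_{r\ne0}\sigma(c(r^2m,r\mu))\,(r\sqrt m)^k\int_0^\infty e^{-4\pi r^2mv}v^{k-1}dv .$$
Thus
$$p_C(F_{h^\sigma})=\frac{2\,\Gamma(k)}{(4\pi)^k}\,\frac{\vol(C)}{m^{3/2}}\,D_1(h^\sigma,m,\mu;k).$$
The value $L(2,\chi_{-m})$ in \eqref{humbert} cancels the denominator in Lemma~\ref{dirichlet}.
\end{proof}

\noindent
Let $h_1,h_2\in S(f)$ have coefficients in $E$. The two lemmas show that $F_{h_2^\sigma}^\sharp=\Omega_\sigma h'^\sigma$ for one $h'\in S_\kappa$ with coefficients in $E$. Proposition~\ref{petersson} then gives
\begin{equation}\label{norm}
(F_{h_1^\sigma},F_{h_2^\sigma})=(h_1^\sigma,F^\sharp_{h_2^\sigma})\sim\Omega_\sigma\Omega'_\sigma .
\end{equation}

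The cycles $C$ are not compact, and the eigenvalues of $H(f)$ may also occur at the boundary, cf.\ \cite{Pe}. So we still have to check that the $p_C$ are periods of the pure Hodge structure $H(f)$.

\begin{lm}\label{functional}
There is an $E$-linear form on $H(f)$ which, for every $\sigma$, takes the value $p_C(F)$ on the classes $\omega_F$.
\end{lm}
\begin{proof}
Integration over $C$ is a rational linear form on $H^3_c$. A cusp form decreases rapidly, so it defines a class in $H^3_c$ \cite{Bl}, and on this class the linear form takes the value $p_C(F)$.

The kernel of $H_c^3\to H^3$ is the image of the second cohomology of the Borel--Serre boundary. On the image of a class $b$, the linear form is the integral of $b$ over $\partial C$. The cusps of $C$ correspond to isotropic lines in $x^\perp$. Hence $\partial C$ is a union of tori, each contained in one fibre of a face for a Siegel parabolic subgroup, with Levi factor $M$ and nilradical $\mathfrak n$. Restriction to these fibres factors through the zeroth cohomology of the locally symmetric space of $M$ with values in $H^2(\mathfrak n,\V)$. The resulting Hecke module is induced from characters, and its spinor $L$-functions are products of Dirichlet $L$-functions. So the restriction is zero if $b$ lies in the generalized eigenspace of $f$.
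\end{proof}

\begin{proof}[Proof of Theorem~\ref{hodge}]
The map $Z\mapsto\bar Z$ induces an $E$-linear involution $\iota$ of $H(f)$. It exchanges the two Hodge types, so its eigenspaces $H^\pm$ have the same dimension $d$. It reverses the orientation of $X$, so $H^\pm$ are isotropic and dual to each other under the cup product $\<\ ,\ \>$. It preserves the oriented cycles $C$, so the linear forms of Lemma~\ref{functional} vanish on $H^-$.

If all periods $p_C$ of a lift $F$ vanish, then $F^\sharp=0$. Then $F$ is orthogonal to all lifts, and so $F=0$. Therefore the linear forms span the dual of $H^+$.

Choose $\K$-invariant forms $h_1,\dots,h_d\in S(f)$ with coefficients in $E$ whose lifts are a basis of the holomorphic forms. Let $\omega_j^\sigma$ be the class attached to $F_{h_j^\sigma}$. By Lemma~\ref{period} there is a basis $e_1,\dots,e_d$ of $H^+$ such that, for all $\sigma$,
$$\omega_j^\sigma=\Omega_\sigma e_j+iy_j^\sigma,\qquad y_j^\sigma\in H^-\otimes_\sigma\C .$$
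The class $\iota\bar\omega_j^\sigma$ is holomorphic and has the same component in $H^+$. So it equals $\omega_j^\sigma$, and $y^\sigma_j$ is real. From $\<\omega^\sigma_l,\omega^\sigma_j\>=0$ we get
$$\<\omega_l^\sigma,\bar\omega_j^\sigma\>=-2i\,\Omega_\sigma\<e_l,y_j^\sigma\>.$$
Comparison with \eqref{cup} and \eqref{norm} gives $\<e_l,y_j^\sigma\>\sim\Omega'_\sigma$. Hence there is a basis $e'_1,\dots,e'_d$ of $H^-$ with
\begin{equation}\label{classes}
\omega_j^\sigma=\Omega_\sigma e_j+i\,\Omega'_\sigma e'_j\qquad\hbox{for all }\sigma .
\end{equation}

On the other side, modular symbols define $E$-linear forms on $M(f)$, by the theorem of Manin and Drinfeld. The integral $\int_0^{i\infty}f^\sigma(\tau)\tau^{k-1}d\tau$ is a fixed non-zero rational multiple of $i^k\Omega_\sigma$. The symbol for $\tau^{2k-4}$, twisted by $\chi$, gives such a multiple of $i^{k+1}\Omega'_\sigma$; for odd $k$ this uses that the Gauss sum of $\chi$ is $2i$. The quotient of the two values is not real, so the two linear forms are independent. Thus $M(f)$ has a basis $e,e'$ in which the Eichler--Shimura class of $f^\sigma$ is $i^k(\Omega_\sigma e+i\Omega'_\sigma e')$. By \eqref{classes}, the maps $e\mapsto e_j$, $e'\mapsto e'_j$ give an isomorphism of Hodge structures $M(f)^d\to H(f)$.
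\end{proof}

\section{The Hermitian fourfold}

\noindent
We turn to Theorem~\ref{motive}, and we now take motives with coefficients in $\bar\Q$. Let $\mathcal M$ be the class of motives whose simple constituents are Tate twists of motives of newforms or of Dirichlet characters. It is closed under subquotients, extensions and duals. It contains the cohomology of all fibre powers of the universal elliptic curves with full level structure.

Let $K$ be an imaginary quadratic field and $G=\U(2,2)$ its quasi-split unitary group. Let $\mathcal S$ be the Shimura variety of level $N$ for the corresponding similitude group. It is a fourfold over $\Q$, with a universal abelian fourfold $\mathcal B$. The inclusion $\Sp_4\subset G$ gives a map $\mathcal A_2[N]\to\mathcal S$, along which $\mathcal B$ becomes the square of the universal surface.

Let $R$ be the $2a$-th tensor power of the relative first cohomology of $\mathcal B$. Then $H^i(\mathcal S,R)$ is the summand of $H^{i+2a}(\mathcal B^{2a})$ on which doubling in each factor acts by 2. Let $\lambda$ be the class of the Hodge line bundle.

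\begin{prop}\label{kernel}
The kernel of $\lambda:H^3(\mathcal S,R)\to H^5(\mathcal S,R)(1)$ belongs to $\mathcal M$.
\end{prop}
\begin{proof}
By \cite[Ch.~7, 9, 12]{Pi} the variety $\mathcal B^{2a}$ has a smooth projective toroidal compactification over $\Q$. Its boundary strata are finite quotients of the mixed Shimura varieties of the rational boundary components. In our case the underlying pure data are those of $\operatorname{GL}_2$ and $\operatorname{GL}_1$. So each stratum is a finite quotient of a torsor under a split torus, over a fibre power of a universal elliptic curve or over the spectrum of a cyclotomic field. It follows that the cohomology of the boundary lies in $\mathcal M$. By the two long exact sequences of the compactification and by duality, so does the kernel of $H^5_c(\mathcal S,R)\to H^5(\mathcal S,R)$.

For a motive $M$ let $\rho(M)$ be the total rank of the constituents outside $\mathcal M$. Poincar\'e duality and the previous paragraph give
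$$\rho(H^3)=\rho(H^5_c)=\rho(H^5_!).$$
The map $H^5_c\to H^5$ factors through the intersection cohomology of the Satake compactification. There $\lambda$ is ample, and the hard Lefschetz theorem gives $IH^5=\lambda\, IH^3$. Hence $H^5_!\subset\lambda H^3$, and
$$\rho(\ker\lambda)=\rho(H^3)-\rho(\lambda H^3)\le0.\qedhere$$
\end{proof}

\noindent
Next we produce classes in this kernel. The stabilizer in $G$ of an isotropic line is the Klingen parabolic subgroup. It has Levi factor $K^\times\times\U(1,1)$ and modulus $|\cdot|_K^3$. Let $\delta$ be a unitary cuspidal representation of the Levi factor, trivial on $\R_{>0}\subset\C^\times$, and let $I(\delta,s)$ be the representation unitarily induced from $\delta|\cdot|_K^s$. Its Eisenstein series have at most simple poles for real $s>0$, and the residues are square integrable \cite{MW}.

Let $\E$ be the representation of $G$ with highest weight $(a,0,0,-a)$. It is self-dual and occurs in $R_\C$. Let $\mathcal R$ be the span of the residues at $s=1/2$, for those $\delta$ for which $I(\delta,1/2)$ has the infinitesimal character
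\begin{equation}\label{inf}
(a+\tfrac32,\ \tfrac12,\ -\tfrac12,\ -a-\tfrac32)
\end{equation}
of $\E$. Put $K_\infty=\U(2)\times\U(2)$, and let $\p$ be the complexified tangent space of the domain of $G$. The elements of $\operatorname{Hom}_{K_\infty}(\bigwedge^i\p\otimes\E,\mathcal R)$ define $\E$-valued differential forms on the neutral component of $\mathcal S$, for a suitable $N$. We call them \emph{residual}. They are closed and coclosed, since $\mathcal R$ is unitary \cite[II.3.1]{BW}. The next lemma is a case of a phenomenon studied by Rohlfs and Speh \cite{RS}.

\begin{lm}\label{exact}
Every residual form of degree five is exact.
\end{lm}
\begin{proof}
The component of $\delta$ on $\U(1,1)(\R)$ is unitary and infinite dimensional, and its infinitesimal character is regular and integral. So it is a discrete series, and the archimedean component $I_\infty$ of $I(\delta,1/2)$ is a standard module. The residue map factors through its Langlands quotient $J$.

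The other constituents of $I_\infty$ have Langlands exponents of length less than $1/2$ \cite[IV.4.13]{BW}. For a unitary group the entries of such an exponent are halves of differences of entries of \eqref{inf}, so they lie in $\frac12\Z$. Hence these constituents are tempered, and they have cohomology only in degree four \cite[III.5.1]{BW}. It follows that $H^5(I_\infty\otimes\E)\to H^5(J\otimes\E)$ is onto. The complex of $J$ has zero differential. So a residual five-form is a sum of forms $\operatorname{Res}\mathcal E(c,s)$, where $\mathcal E$ denotes the Eisenstein series and $c$ is a cocycle with values in some $I(\delta,1/2)$.

Extend $c$ to a flat section. Then $d\mathcal E(c,s)=(s-\frac12)\mathcal E(c_1,s)$ for a cochain $c_1$. By Kuga's lemma the Laplacian acts on $\mathcal E(c,s)$ by $\gamma(s^2-\frac14)$, with a constant $\gamma\ne0$. Thus
$$\gamma(s^2-\tfrac14)\,\mathcal E(c,s)=dd^*\mathcal E(c,s)+(s-\tfrac12)\,d^*\mathcal E(c_1,s).$$
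Take the constant terms of the Laurent expansions at $s=1/2$. The left side gives $\gamma\operatorname{Res}\mathcal E(c,s)$. The first term on the right gives an exact form. The last term gives $d^*\operatorname{Res}\mathcal E(c_1,s)$, which is zero.
\end{proof}

\noindent
The class $\lambda$ is represented by a multiple of the invariant K\"ahler form, and the product of this form with a residual form is residual. So \emph{every residual three-form defines a class in the kernel of $\lambda$}.

\section{Extension of theta series}

\noindent
We assume that $L(f,k-1)\ne0$, and we fix $\Pi$ and $B$ as in (B). For a group $H$ we write $[H]=H(\Q)\backslash H(\A)$. Put $r=k-2$. Let $\mathcal H$ be the space of pluriharmonic polynomials on $B_\R^2$ which transform under $\operatorname{GL}_2$ by $\det^r$. Under the two factors $\operatorname{SU}(2)$ of $\SO(4)$ it decomposes as
\begin{equation}\label{two}
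\mathcal H=(\Sym^{2r}\boxtimes1)\oplus(1\boxtimes\Sym^{2r}).
\end{equation}
For a polynomial $P$ and a Schwartz function $\varphi$ on $B(\A_f)^2$, let $\theta_{P,\varphi}(g,h)$ be the theta kernel on $\Sp_4\times\operatorname O(B)$ whose archimedean component is $P$ times the Gaussian. By (B) and \cite{KV} there is a holomorphic $F\in\Pi$ whose restriction to $\Sp_4$ is a non-zero combination of theta series with $P\in\mathcal H$. So the functions
$$\Psi_{P,\varphi}(h)=\int_{[\Sp_4]}\theta_{P,\varphi}(g,h)\overline{F(g)}\,dg,\qquad P\in\mathcal H,$$
are not all zero. Their span is stable under right translation.

\begin{lm}\label{torus}
There is a rational plane $W_2\subset B$ such that some $\Psi_{P,\varphi}$ has a non-zero integral over $[\SO(W_2)]$.
\end{lm}
\begin{proof}
Let $\Psi=\Psi_{P,\varphi}\neq0$. The function $\int_{[\operatorname O(B)]}\theta_{P,\varphi}(g,h)\overline{\Psi(h)}\,dh$ has inner product $\|\Psi\|^2$ with $F$. So it has a non-zero Fourier coefficient. The polynomial $P$ vanishes on linearly dependent pairs, so this coefficient belongs to a pair of vectors which span a plane $W_1$. By unfolding, some translate of $\Psi$ has a non-zero integral over $[\operatorname O(W_1^\perp)]$. This integral is an average of integrals of translates over $[\SO(W_1^\perp)]$.
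\end{proof}

\noindent
We may assume that $P$ lies in one summand $\mathcal H^+$ of \eqref{two}. Put $W_1=W_2^\perp$. The discriminant of $B$ is a square. Therefore $W_1$ and $W_2$ are Hermitian lines over \emph{the same} imaginary quadratic field $K$, and $B$ becomes a Hermitian plane $W=W_1\oplus W_2$. If we conjugate the action of $K$ on $W_2$, the centre of $\U(W_\R)$ moves from one factor of $\SO(4)$ to the other. We choose the action for which the centre acts trivially on $\mathcal H^+$. We use this field $K$ in the previous section, and we put $T=\U(W_2)=\SO(W_2)$.

The same Schwartz functions define theta kernels on $G\times\U(W)$, for the trivial splitting character. They agree with the previous ones on $\Sp_4\times\U(W)$.

For $(x_1,x_2)\in W_\R^2$ let $z_j$ be the complex coordinate of $x_j$ in $W_1$, and let $w_j$ be the conjugate of its coordinate in $W_2$. Let $\mathcal P$ be the space of polynomials of bidegree $(r,r)$ in $z$ and $w$. It contains
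$$P_0=(z_1w_2-z_2w_1)^r,$$
which generates the irreducible $\U(W_\R)$-module $\mathcal H^+$. Write the holomorphic tangent space of the domain of $G$ as $\p^+=A\otimes A'$, where $A$ and $A'$ are two-dimensional representations of the two factors of $K_\infty$. By \cite{KV}, the product of $\mathcal P$ with the Gaussian is the lowest $K_\infty$-type
\begin{equation}\label{ktype}
\Sym^rA\otimes\Sym^rA'\otimes\det A\otimes\det A'
\end{equation}
of an irreducible lowest weight module. This module has the infinitesimal character \eqref{inf}.

Let $\mathcal C$ be the space of automorphic forms on $\U(W)$ of archimedean type $\mathcal H^+$. It is admissible and unitary. Let $\mathcal C_0$ be the submodule of those forms all of whose translates have integral zero over $[T]$, and let $\mathcal C_1$ be its orthogonal complement. By Lemma~\ref{torus}, the restrictions of the $\Psi_{P,\varphi}$ with $P\in\mathcal H^+$ do not all lie in $\mathcal C_0$. Since $P_0$ generates $\mathcal H^+$, some $\Psi_{P_0,\varphi}$ is not orthogonal to some $\phi\in\mathcal C_1$. We fix these $\varphi$ and $\phi$, and we define automorphic forms on $G$ by
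$$\Theta_P(g)=\int_{[\U(W)]}\theta_{P,\varphi}(g,h)\overline{\phi(h)}\,dh,\qquad P\in\mathcal P .$$
The restriction $F_0$ of $\Theta_{P_0}$ to $\Sp_4$ is a combination of theta series with coefficient $P_0$. So it is a holomorphic cusp form of weight $k$. Changing the order of integration gives
\begin{equation}\label{nonzero}
\int_{[\Sp_4]}F_0\bar F\,dg\ne0 .
\end{equation}
The following lemma is of a kind familiar from towers of theta lifts, cf.\ \cite{Mo}.

\begin{lm}\label{residual}
The forms $\Theta_P$ belong to $\mathcal R$.
\end{lm}
\begin{proof}
First we show that $\Theta_P$ is orthogonal to every cusp form $\beta$ on $G$. Since $\phi\in\mathcal C_1$, it is enough to show that every theta lift of $\bar\beta$ to $\U(W)$ has integral zero over $[T]$. By the decomposition $W=W_1\oplus W_2$, such an integral is a sum of terms
$$\int_{[G]}\bar\beta(g)\,\theta_1(g)\int_{[T]}\theta_2(g,t)\,dt\,dg,$$
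where $\theta_j$ is a theta function of the line $W_j$. By the Siegel--Weil formula for an anisotropic Hermitian space, the inner integral is a value of an analytically continued Siegel Eisenstein series on $G$; see \cite{GQT} and the references given there. We replace it by that series, with $\operatorname{Re}s$ large, and unfold.

We have to integrate the section against the constant term of $\bar\beta\theta_1$ along the Siegel parabolic subgroup. This constant term is a sum over $x\in W_1^2$. Each summand is the value of the Schwartz function at $x$, times the conjugate of the Fourier coefficient of $\beta$ at the Gram matrix of $x$. The summand for $x=0$ vanishes by cuspidality. The other vectors form a single orbit under $\operatorname{GL}_2(K)$, with a representative $(0,x_2)$. The upper triangular unipotent subgroup of $\operatorname{GL}_2$ fixes this vector and leaves the section invariant. So the Fourier coefficient of $\beta$ is integrated over this subgroup. The result contains the constant term of $\beta$ along the Klingen parabolic subgroup as an inner integral, and it is zero. By analytic continuation the integral vanishes for all $s$.

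Next we compute the constant terms of $\Theta_P$. The space $W$ is anisotropic. So the constant term along the Siegel parabolic subgroup comes from the vector $0$ alone, and it vanishes because $\phi$ has mean zero. The constant term along the Klingen parabolic subgroup comes from the vectors $(0,x_2)$. By the previous sentence it is cuspidal on the Levi factor. The ideles of $K$ act on it by $|\cdot|_K=|\cdot|_K^{3/2-1/2}$, so its only exponent is $-1/2$.

Hence $\Theta_P$ is square integrable, and its cuspidal support lies on the Klingen parabolic subgroup. By Langlands' description of the discrete spectrum \cite{MW}, it is a sum of residues at $s=1/2$. Its infinitesimal character is \eqref{inf}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{motive}]
We turn the forms $\Theta_P$ into a three-form. The extreme Hodge piece of $\E$ is $\Sym^aA\otimes\Sym^aA'$. For bases $\alpha,\alpha'$ of $A$ and $\beta,\beta'$ of $A'$, both of determinant one, put
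$$j(\alpha^r\otimes\beta^r)=(\alpha\otimes\beta)\wedge(\alpha\otimes\beta')\wedge(\alpha'\otimes\beta)\otimes(\alpha^a\otimes\beta^a).$$
The right side does not depend on $\alpha'$ and $\beta'$, and it has bidegree $(r,r)$ in $\alpha$ and $\beta$. So $j$ is an embedding of the $K_\infty$-type \eqref{ktype} into $\bigwedge^3\p^+\otimes\E$. The adjoint of $j$, followed by $P\mapsto\Theta_P$, is a three-form $\xi$. It is residual by Lemma~\ref{residual}. We extend it by zero to the other components of $\mathcal S$, for a sufficiently divisible $N$. Its class lies in $\ker\lambda\otimes\C$.

On restriction to $\Sp_4$ the spaces $A$ and $A'$ are identified, and $\p^+$ is projected onto $\Sym^2A$. Up to a non-zero constant, $j$ becomes the map
$$\alpha^r\otimes\beta^r\longmapsto\det(\alpha,\beta)\,\alpha^a\otimes\beta^a .$$
This map is onto $\Sym^aA\otimes\Sym^aA$. So it sends the line of $\SL_2$-invariants, which is spanned by $P_0$, onto the line of invariants. The latter has weight $(a,a)$ and generates a copy of $\V$ in $\E$. The component of the restriction of $\xi$ in this copy is therefore a non-zero multiple of $\omega_{F_0}$, supported on the neutral component of $\mathcal A_2[N]$.

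By Weyl's description of the symplectic invariants, the projection from $R_\C$ to this copy of $\V$ is a linear combination of maps induced by algebraic correspondences over $\mathcal A_2[N]$. Proposition~\ref{kernel} now shows that the class of $\omega_{F_0}$ lies in the complexification of a submotive of $H^3(\mathcal A_2[N],\V)$ which belongs to $\mathcal M$. The form $F_0$ is cuspidal, so we may intersect this submotive with $H^3_!$. By \eqref{nonzero}, the intersection has a non-zero projection to the isotypic part of $\Pi$.

The Galois representation of $M(\Pi)$ is irreducible, so $M(\Pi)$ is simple. Hence it belongs to $\mathcal M$, and it is a Tate twist of the motive of a newform. Comparing Galois representations we get $M(\Pi)\cong M(f)$.

This holds for every $\Pi$, so $H(f)$ and $M(f)^d$ become isomorphic when the coefficients are extended to $\bar\Q$. The isomorphisms form a Zariski open subset of a space of morphisms which is defined over $E$. So there is one with coefficients in $E$.
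\end{proof}

\section{Two applications}

\noindent
We return to the setting of \cite{CFS}. Let $\Gamma\subset\Sp(4,\R)$ be commensurable with $\Sp(4,\Z)$, and let $Y$ be a smooth projective model of $\HH_2/\Gamma$. Assume that $h^{3,0}(Y)=1$, and that the three-form is a Saito--Kurokawa lift of a newform $f$ with rational coefficients.

For some $N$, a smooth compactification of a component of $\mathcal A_2[N]$ maps onto $Y$. By semisimplicity, the restriction of $H(f)$ to this component lifts to the compactification. Its direct image in $H^3(Y)$ is a quotient of a sum of copies of $M(f)$, and it contains the three-form. Since $h^{3,0}(Y)=1$, it is a single copy. This gives, without any use of equations:

\begin{thm}
The Hodge structure $M(f)$ is a direct summand of $H^3(Y,\Q)$. Up to a common factor, the periods of the holomorphic three-form generate a lattice commensurable with
$$\Z\,L(f,3)+\Z\,i\,L(f\otimes\chi_{-4},3).$$
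If $Y$ is a rigid Calabi--Yau threefold, its intermediate Jacobian is isogenous to the quotient of $\C$ by this lattice. If $L(f,2)\ne0$, the embedding of $M(f)$ can be chosen to be motivated.
\end{thm}

\noindent
The second application concerns level one. Let $a\ge7$ be odd, and let $f$ be an eigenform of weight $2a+4$ for $\SL(2,\Z)$. Its lift contributes a Hodge structure of rank two over $E$ to $H^3_!(\mathcal A_2,\V)$, cf.\ \cite{Pe}. The stack $\mathcal A_2$ is the moduli stack of genus two curves of compact type. By the decomposition theorem, this Hodge structure therefore occurs in $H^{2a+3}(\overline{\mathcal M}_{2,2a})$. The Hodge structure $M(f)$ occurs in $H^{2a+3}(\overline{\mathcal M}_{1,2a+3})$. So Theorem~\ref{hodge} gives:

\begin{prop}
There is a Hodge class on $\overline{\mathcal M}_{2,2a}\times\overline{\mathcal M}_{1,2a+3}$ which identifies these two Hodge structures. In particular, the Hodge structure of Igusa's form $\chi_{10}$ in $H^{17}(\overline{\mathcal M}_{2,14})$ is that of the elliptic cusp form of weight $18$.
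\end{prop}

\begin{rem}\rm
In this last case the central value vanishes by the functional equation. The lift is then not a quaternary theta series, and the second method does not apply. Whether these Hodge classes are motivated, or even absolutely Hodge, remains open.
\end{rem}

\end{document}
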